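\documentclass[11pt,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Prym}{Prym}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Km}{Km}
\DeclareMathOperator{\CH}{CH}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cH}{\mathcal H}
\newcommand{\Mb}{\overline M}
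\newcommand{\Dh}{\widehat D}

\title[Lagrangian coverings of OG6 sixfolds]{Lagrangian coverings of hyperk\"ahler sixfolds of O'Grady type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
O'Grady conjectured that projective hyperk\"ahler manifolds are covered by Lagrangian subvarieties, and Voisin asked whether they are surface decomposable. We prove both statements for every projective manifold $X$ of OG6 type. More precisely, we construct a K3 surface $S$ and a generically finite correspondence between $X$ and $S^3$ which matches the symplectic forms.

As further consequences, $X$ has a triangle variety, and it has self-correspondences multiplying the symplectic form by any nonzero integer.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a complex projective hyperk\"ahler manifold of dimension $2n$, with symplectic form $\sigma_X$. A \emph{Lagrangian covering} of $X$ is a family of possibly singular Lagrangian subvarieties which sweep out $X$. O'Grady conjectured that such a family always exists, see \cite[Introduction]{VoiLef}. A Lagrangian fibration can exist only when the Picard number is at least $2$, whereas the conjecture also applies to the very general polarized manifold.

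In \cite{VoiTri}, Voisin introduces a stronger property. She calls $X$ \emph{surface decomposable} if there is a generically finite correspondence between $X$ and a product of $n$ surfaces, dominating both, along which $\sigma_X$ becomes a sum of holomorphic $2$-forms pulled back from the factors. She asks whether this always holds, and she verifies it for most of the explicit locally complete families. The classical Lagrangian coverings in Picard number $1$ come from linear sections of cubic and Gushel--Mukai fourfolds, and concern manifolds of $K3^{[n]}$ type. We refer to \cite{FGLZ} for this circle of ideas.

We consider the manifolds of \emph{OG6 type}, that is, the deformations of the sixfold constructed in \cite{OG03}. Those with an isotropic divisor class have a rational Lagrangian fibration \cite{MR}. Those which resolve a singular OG6 variety are rationally dominated by a manifold of $K3^{[3]}$ type with large Picard number \cite{MRS,FF}. Both conditions force the Picard number to be at least $2$, and to our knowledge the literature contains no Lagrangian covering of a manifold of OG6 type with Picard number $1$. Our main theorem has no assumption on the Picard lattice.

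\begin{theorem}[= Theorem~\ref{thm:main}]
Let $X$ be a projective hyperk\"ahler manifold of OG6 type. There exist a projective K3 surface $S$, a symplectic form $\sigma_S$, and a subvariety $\Gamma\subset X\times S^3$, generically finite and surjective over both $X$ and $S^3$, such that
\[
\mathrm{pr}_X^*\sigma_X=\mathrm{pr}_1^*\sigma_S+\mathrm{pr}_2^*\sigma_S+\mathrm{pr}_3^*\sigma_S
\]
on the smooth locus of $\Gamma$. In particular, $X$ is surface decomposable.
\end{theorem}

This settles O'Grady's conjecture for the whole deformation type.

\begin{theorem}[= Corollary~\ref{cor:covering}]
Every projective manifold of OG6 type has a Lagrangian covering. It is also swept out by algebraically coisotropic subvarieties of codimension $1$, and by such subvarieties of codimension $2$.
\end{theorem}

The surface $S$ is elliptic, and its group law can be carried over to $X$. We obtain triangle varieties in the sense of \cite{VoiTri} and self $K$-correspondences in the sense of \cite{VoiK}.

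\begin{theorem}[= Corollary~\ref{cor:triangle}]
Every projective manifold $X$ of OG6 type has a triangle variety. For each integer $m\neq0$, there is a subvariety of $X\times X$, generically finite and surjective over both factors, on which $\mathrm{pr}_2^*\sigma_X=m\,\mathrm{pr}_1^*\sigma_X$.
\end{theorem}

We do not prove that the leaves of our coisotropic subvarieties are constant cycle subvarieties, which is the subject of another conjecture of Voisin \cite{VoiCo}.

The proof goes through certain $6$-dimensional moduli spaces of equivariant symplectic bundles of rank $4$ on K3 surfaces. In \S\ref{sec:cycles}, we attach zero-cycles to isotropic flags in these bundles and extract a surface decomposition. The use of zero-cycles representing $c_2$ follows O'Grady \cite{OG13} and Voisin \cite{VoiRat,VoiTri}. In \S\ref{sec:kummer}, we relate one such moduli space to one manifold of OG6 type, by classical constructions on plane sections of a Kummer quartic. In \S\ref{sec:def}, we extend this relation to every polarization type. Our moduli spaces are fixed loci of a duality, like the relative Prym varieties of \cite{MT,ASF}.

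\subsection*{Notations and conventions}
We work over $\C$, and varieties are irreducible. We write $q$ for the Beauville--Bogomolov form, $\rho$ for the Picard number, and $Z^\nu$ for the normalization of $Z$. Polarizations may be rational classes. A Prym variety of a ramified double cover carries the restriction of the principal polarization of the Jacobian.

\section{Preliminaries}

\subsection{Admissible bundles}

Set $G=(\Z/2)^3$, and let $S$ be a projective K3 surface with a faithful symplectic action of $G$. Each nontrivial element has $8$ fixed points \cite{Nik}. Finite abelian subgroups of $\mathrm{SL}_2$ are cyclic, so there are $56$ points $p$ with nontrivial stabilizer $\{1,g_p\}$. We call them the \emph{special points}. The space
\[
V=H^2(S,\Q)^G
\]
has dimension $8$ and signature $(3,5)$. Its orthogonal complement is algebraic and negative definite. For a $G$-linearized bundle $F$, we write $h^i_G(F)=\dim H^i(S,F)^G$, and $\chi_G(F)$ for the alternating sum. The holomorphic Lefschetz formula gives
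\begin{equation}\label{eq:lef}
8\chi_G(F)=\chi(F)+\frac14\sum_p\tr(g_p|F_p).
\end{equation}

\begin{definition}
An \emph{admissible bundle} is a $G$-linearized bundle $E$ of rank $4$ on $S$, with a $G$-invariant symplectic form, such that the underlying bundle is simple, $c_2(E)=16$, and $\tr(g_p|E_p)=0$ at all special points.
\end{definition}

For such a bundle, $\chi(\Sym^2E)=20-6\cdot16=-76$, and each $g_p$ has trace $2$ on $\Sym^2E_p$. Since $E$ is simple, \eqref{eq:lef} and Serre duality give
\begin{equation}\label{eq:six}
h^0_G(\Sym^2E)=h^2_G(\Sym^2E)=0,\qquad h^1_G(\Sym^2E)=6.
\end{equation}

\subsection{Moduli spaces of sheaves}\label{sec:moduli}

Admissible bundles have Mukai vector $v=(4,0,-12)$. The walls for $v$ are hyperplanes $\zeta^\perp$ with $\zeta\in\NS(S)$ and $-512\le\zeta^2<0$. If the slope stability or semistability of a sheaf changes along a segment of polarizations, then the segment meets a wall which does not contain it \cite[\S4.C]{HL}.

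We say that $\xi\in\NS(S)^G$ is \emph{short} if $-2^{15}\le\xi^2<0$. The hyperplanes $\xi^\perp$, for $\xi$ short, cut the positive cone of $\NS(S)^G_{\mathbb R}$ into open \emph{chambers}. An invariant polarization is \emph{generic} if it lies in a chamber.

\begin{lemma}\label{lem:chamber}
Let $H$ be a generic polarization. All rational classes in the chamber of $H$ are ample, and they define the same slope stable and slope semistable sheaves of class $v$. If a wall $\zeta^\perp$ meets the chamber, then $\zeta\in V^\perp$.
\end{lemma}

\begin{proof}
Suppose that $-512\le\zeta^2<0$ and that $\zeta^\perp$ meets the chamber. Put $\xi=\sum_gg\zeta$. The class $\xi/8$ is the orthogonal projection of $\zeta$ to $V$, so $\xi^2\ge64\zeta^2$. By the Hodge index theorem, $\xi$ is zero or short, hence it is zero. Now apply this to the walls and to the $(-2)$-classes.
\end{proof}

Fix a generic polarization $H$. By the lemma, $H+\kappa$ lies on no wall for a small general $\kappa\in V^\perp$. Let $M$ be the moduli space of Gieseker semistable sheaves of class $v$ for $H+\kappa$. They are all slope semistable for $H$. Let $M^\circ\subset M$ be the open set of vector bundles which are slope stable for $H$. It will always be nonempty in what follows. We use the following results.

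\begin{itemize}
\item The space $M$ is a locally factorial, terminal, irreducible symplectic variety of dimension $98$, and relative moduli spaces form flat families \cite{KLS,PR23}. The Donaldson map, given on the stable locus by the slant product with $c_2$, is a morphism of Hodge structures $\mu\colon H^2(S,\Q)\to H^2(M,\Q)$. It is compatible with deformations and sends $\sigma_S$ to a symplectic form $\sigma_M$ \cite{PR24}.
\item The class $\mu(H)$ is semiample. The associated map to the Donaldson--Uhlenbeck space identifies two sheaves if and only if their slope graded objects have isomorphic double duals and the same cycle of singularities \cite{Li}, \cite[Thm.~8.2.11]{HL}.
\end{itemize}

Let $M\to\Mb$ be the Stein factorization of this map. It is an open embedding on $M^\circ$. Set $G^+=G\times\Z/2$, where the second factor acts on $M^\circ$ by $E\mapsto E^\vee$.

\begin{lemma}\label{lem:Mbar}
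The complement of $M^\circ$ in $\Mb$ has codimension at least $2$, and $\Mb$ depends only on the chamber of $H$. The map $\mu$ descends to $\mu\colon V\to H^2(\Mb,\Q)$, and sends every rational class of the chamber to an ample class. The group $G^+$ acts regularly and symplectically on $\Mb$.
\end{lemma}

\begin{proof}
Up to finitely many choices, a point of $\Mb$ is given by slope stable bundles $E_i$ of degree $0$ and rank $r_i$, and a cycle of length $l$. Put $k_i=c_2(E_i)-\frac{r_i-1}{2r_i}c_1(E_i)^2\geq0$. The Hodge index theorem gives $\sum k_i+l\le16$, and these data depend on $\sum(2r_ik_i-2r_i^2+2)+2l$ parameters. This number is at most $96$ if all $r_i\le3$, and equals $98-6l$ otherwise. The first claim follows. In particular, $\Mb$ is the Proj of the section ring of $\mu(H)$ on $M^\circ$.

By Lemma~\ref{lem:chamber}, $\mu(H')$ is semiample on $M$ for all rational $H'$ in the chamber. As the chamber is open, a curve of degree zero for one of these classes has degree zero for all of $\mu(\NS(S)^G)$. So they all define the same contraction. Transcendental classes also vanish on the contracted curves. Since $\Mb$ has rational singularities, $\mu(V)$ descends.

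Finally, $G^+$ fixes the classes $\mu(V)$ on $M^\circ$. It therefore preserves $\sigma_M$, and it preserves an ample line bundle up to torsion, because the irregularity vanishes. A birational map which is an isomorphism in codimension $1$ and has this property is regular.
\end{proof}

\begin{definition}
An \emph{admissible component} for $(S,H)$ is an irreducible component $Z$ of the fixed locus of $G^+$ in $\Mb$ which contains a slope stable admissible bundle.
\end{definition}

The tangent space to the fixed locus at such a bundle is $H^1(\Sym^2E)^G$, so $\dim Z=6$ by \eqref{eq:six}. The following data are locally constant on the fixed locus in $M^\circ$: the obstruction to a linearization, the sign of the bilinear form, the character by which $G$ scales it, and the vanishing of the traces. Hence every point of $Z\cap M^\circ$ is an admissible bundle. \'Etale locally, $Z\cap M^\circ$ carries a family which is universal for deformations of equivariant symplectic bundles.

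\subsection{Technical lemmas}

We first record a fact from linear algebra.

\begin{lemma}\label{lem:linear}
Let $V_0$ be a symplectic vector space of dimension $2n$, and let $V_1,\dots,V_N$ be symplectic planes. Let $L\subset V_0\oplus\dots\oplus V_N$ be a Lagrangian subspace which surjects onto $V_0$. There are a set $I\subset\{1,\dots,N\}$ with $N-n$ elements and linear forms $\lambda_i\in V_i^*$, $i\in I$, whose common kernel in $L$ maps isomorphically onto $V_0$.
\end{lemma}

\begin{proof}
The kernel $K$ of $L\to V_0$ is isotropic of dimension $N-n$. Choose a maximal collection of forms $\lambda_i\in V_i^*$, $i\in I$, which are independent on $K$. It suffices to show that a vector $k=(k_i)\in K$ killed by all of them is zero. By maximality, $k_i=0$ for $i\notin I$. For $i\in I$, the symplectic pairing with $k_i$ is a multiple $c_i\lambda_i$, because $V_i$ is a plane. As $K$ is isotropic, $\sum c_i\lambda_i$ vanishes on $K$. Thus all $c_i$ vanish, and $k=0$.
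\end{proof}

We say that a projective hyperk\"ahler sixfold $X$ has \emph{property $(*)$} if there are a projective K3 surface $S$ and a $6$-dimensional subvariety $\Gamma\subset X\times S^3$, dominating $X$, on which
\[
\mathrm{pr}_X^*\sigma_X=\sum_{i=1}^3\mathrm{pr}_i^*\sigma_S
\]
for suitable symplectic forms. The left hand side is generically nondegenerate, so $\Gamma$ also dominates $S^3$. Pulling back to $\Gamma$, pushing forward to $S^3$ and projecting to the first K\"unneth factor gives a morphism of Hodge structures
\begin{equation}\label{eq:corr}
H^2(X,\Q)\longrightarrow H^2(S,\Q).
\end{equation}
It is nonzero on $\sigma_X$, so it identifies the transcendental parts.

\begin{lemma}\label{lem:special}
Consider a smooth projective family of hyperk\"ahler sixfolds over a variety. If $(*)$ holds for the fibres over a nonempty Euclidean open set, then it holds for all fibres.
\end{lemma}

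\begin{proof}
The data $(S,\Gamma)$ are parametrized by countably many varieties, one of which dominates the base. After a proper surjective base change, they are defined in a family over a dense Zariski open set. A given fibre is then the central fibre $X_0$ of a family over a small disc in an algebraic curve, with $(S_t,\Gamma_t)$ defined for $t\ne0$.

For very general $t$, the local monodromy is trivial on the transcendental lattice of $S_t$ by \eqref{eq:corr}, and it is finite on $\NS(S_t)$. After a base change, the surfaces $S_t$ therefore extend to a smooth family of K3 surfaces, bimeromorphic to a projective one \cite{Kul,PP}. The central fibre $S_0$ has a divisor class of positive square, so it is projective.

Choose relative symplectic forms over the whole disc. On $\Gamma_t$, a form
\[
\tau_t=\mathrm{pr}_X^*\sigma_{X_t}-c(t)\sum\mathrm{pr}_i^*\sigma_{S_t}
\]
vanishes. Comparing the volumes of $X_t$ and $S_t^3$ shows that $|c(t)|$ is bounded above and away from zero. So $c$ extends with $c(0)\ne0$. Let $\omega$ be a Hermitian form on the total space. The integral of $\tau_t\wedge\overline\tau_t\wedge\omega^4$ over $\Gamma_t$ is zero, and by continuity the same holds for the limit cycle $\Gamma_0$. The integrand is nonnegative, so $\tau_0$ vanishes on each component of $\Gamma_0$. One of these components dominates $X_0$.
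\end{proof}

\section{From isotropic flags to zero-cycles}\label{sec:cycles}

The goal of this section is the following criterion.

\begin{theorem}\label{thm:criterion}
If a projective hyperk\"ahler sixfold $X$ has a dominant rational map to an admissible component $Z$, then $X$ has property $(*)$.
\end{theorem}

Choose a smooth variety $U$, \'etale over $X$ and over $Z\cap M^\circ$, carrying a universal family of admissible bundles. Let $\cO(1)$ be the pullback to $S$ of an ample line bundle on $S/G$, with its natural linearization, and write $c_1(\cO(1))^2=8d$. We fix integers $m'\gg m\gg0$.

\subsection{The first section}

For $E\in U$, the bundle $E(m)$ has no higher cohomology, and \eqref{eq:lef} gives $h^0_G(E(m))=2m^2d-1$. Invariant sections generate the fibres at the nonspecial points, and generate the invariant planes at the special ones. A general invariant section $s$ therefore vanishes nowhere. The pairs $(E,[s])$ with $s$ nowhere vanishing form an open subset $W_1$ of a projective bundle over $U$, and
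\[
\dim W_1=2m^2d+4.
\]
To such a pair we attach the rank $2$ bundle $E'=\cO(-m)^\perp/\cO(-m)$. Its determinant is trivial, $c_2(E')=16+8m^2d$, and each $g_p$ acts on $E'_p$ by $-1$.

The next proof uses the standard fact that parabolic reductions give Lagrangian correspondences (see for instance \cite{Saf}). We need it only on tangent spaces.

\begin{lemma}\label{lem:first}
For every point of $W_1$, we have $h^0_G(\ad E')=0$. For fixed $E$, only finitely many $[s]$ give the same equivariant bundle $E'$ up to isomorphism.
\end{lemma}

\begin{proof}
Let $\mathfrak g=\Sym^2E$ be the adjoint bundle, and let $\mathfrak p\subset\mathfrak g$ be the stabilizer of $\cO(-m)\subset E$. Its Levi quotient is $\mathfrak l=\mathfrak p/\mathfrak p^\perp=\cO\oplus\ad E'$. Equip $\mathfrak g\oplus\mathfrak l$ with the trace form on $\mathfrak g$ and the opposite of the induced form on $\mathfrak l$. Then $\mathfrak p$ is a maximal isotropic subbundle, so we have an exact sequence
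\[
0\to\mathfrak p\to\mathfrak g\oplus\mathfrak l\to\mathfrak p^\vee\to0.
\]
By Serre duality, the image of
\begin{equation}\label{eq:lag}
H^1(\mathfrak p)^G\longrightarrow H^1(\mathfrak g)^G\oplus H^1(\ad E')^G
\end{equation}
is its own orthogonal, so it has half the dimension of the target. Formula \eqref{eq:lef} gives
\[
8\chi_G(\ad E')=6-4c_2(E')+42=-16-32m^2d.
\]
Together with \eqref{eq:six}, this shows that the image has dimension $2m^2d+4+h^0_G(\ad E')$.

On the other hand, $H^1(\mathfrak p)^G$ is the space of first order deformations of the pair formed by $E$ and its line subbundle. Line bundles on $S$ are rigid, and $E$ has no infinitesimal symplectic automorphisms. So this space is the tangent space of $W_1$, of dimension $2m^2d+4$. It follows that $h^0_G(\ad E')=0$ and that \eqref{eq:lag} is injective. In particular, $E'$ cannot be constant along a curve in a fibre of $W_1\to U$.
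\end{proof}

\subsection{The second section}

The bundle $E'(m')$ has no higher cohomology, and
\[
8h^0_G(E'(m'))=4-c_2(E')+8m'^2d-28=8\bigl((m'^2-m^2)d-5\bigr).
\]
An invariant section vanishes at each special point, with arbitrary differential there. By Bertini's theorem, a general invariant section $s'$ has a finite reduced zero scheme $\Sigma$. This scheme consists of the $56$ special points and of $N$ free orbits, where $8N+56=c_2(E'(m'))$, that is,
\[
N=(m^2+m'^2)d-5.
\]
The triples $(E,[s],[s'])$ of this kind form a variety $W_2$ of dimension
\[
(2m^2d+4)+\bigl((m'^2-m^2)d-6\bigr)=N+3.
\]

\begin{lemma}\label{lem:second}
The map $(E,[s],[s'])\mapsto(E,\Sigma)$ has finite fibres.
\end{lemma}

\begin{proof}
Consider the Koszul sequence
\[
0\to\cO\to E'(m')\to I_\Sigma(2m')\to0.
\]
It gives $H^1(I_\Sigma(2m'))\simeq H^2(\cO)=\C$. By Serre duality, a nonsplit extension of this form is unique up to a scalar. Hence $\Sigma$ determines the equivariant pair $(E',s')$ up to isomorphism. By Lemma~\ref{lem:first}, there are finitely many possibilities for $[s]$, and at most one $[s']$ for each of them.
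\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
Choose representatives $z_1,\dots,z_N$ of the free orbits in $\Sigma$. By Lemma~\ref{lem:second}, we obtain a locally closed subvariety $W\subset U\times S^N$ of dimension $N+3$ which dominates $U$. The class
\[
c_2(E)-\sum_{g\in G}\sum_{i=1}^Ngz_i\in\CH_0(S)
\]
is constant on $W$. Let $\sigma_U$ be the $2$-form on $U$ induced from $\sigma_S$ by the second Chern class of the universal family. Mumford's theorem \cite{Mum68} gives $\sigma_U=8\sum_i\mathrm{pr}_i^*\sigma_S$ on $W$.

Up to a nonzero factor, $\sigma_U$ and the pullback of $\sigma_M$ have the same class in $H^2(U,\C)$. Both extend holomorphically to a smooth compactification of $U$, so they are proportional as forms. The pullback of $\sigma_M$ to $X$ is a nonzero holomorphic $2$-form. Thus $\sigma_U$ is a nonzero multiple of $\sigma_X$.

At a general point, the tangent space of $W$ is therefore Lagrangian and surjects onto that of $U$. Take $I$ and $\lambda_i$ as in Lemma~\ref{lem:linear}. For $i\in I$, choose a curve $C_i\subset S$ which is smooth at $z_i$ with tangent line $\ker\lambda_i$. Near our point, the conditions $z_i\in C_i$ cut out a smooth sixfold in $W$, \'etale over $U$. The forms $\mathrm{pr}_i^*\sigma_S$, $i\in I$, vanish on it. Project it to $X$ and to the three remaining factors $S$, and let $\Gamma$ be the closure of the image.
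\end{proof}

\section{Studying the plane sections of a Kummer quartic}\label{sec:kummer}

Let $(B,\theta)$ be a very general principally polarized abelian surface, and let $\Km\subset\PP^3$ be its Kummer quartic. A general plane section $F$ of $\Km$ has an \'etale double cover $\widetilde F\in|2\theta|$, defined by a point $\eta$ of order $2$ in $J=\Jac(F)$.

Consider the moduli space of sheaves on $B$ with Mukai vector $(0,2\theta,-4)$, and the Albanese fibre containing the sheaves $\cO_{\widetilde F}$. Its symplectic resolution $X_B$ is of OG6 type, and $\rho(X_B)=3$ \cite{PR13}. It has a Lagrangian fibration over $|2\theta|$ with generic fibre
\[
\ker\bigl(\Jac(\widetilde F)\to B\bigr)=J/\langle\eta\rangle.
\]
The group $B[2]\times B^\vee[2]$ acts on $X_B$ by translation and tensor product. It acts trivially on $H^2(X_B,\Z)$, and its nontrivial elements have fixed loci of dimension at most $2$ \cite{MW}. The factor $B[2]$ preserves the zero section. The factor $B^\vee[2]$ acts on the fibres by translations by $\eta^\perp/\langle\eta\rangle$, where the orthogonal is taken in $J[2]$ \cite{Mum74}. We prove the following.

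\begin{theorem}\label{thm:example}
There is a subgroup $\Delta\subset B[2]\times B^\vee[2]$ such that $X_B/\Delta$ is birational to an admissible component, for a K3 surface $S$ such that $\NS(S)^G$ has rank at least $3$.
\end{theorem}

\subsection{Two curves of genus one}\label{sec:curves}

Put $r(a,b)=\bigl(\sqrt{-1}(a^2+b^2),\,a^2-b^2,\,2ab\bigr)$, so that $\sum r_i^2=0$. Write points of $\C^4$ as $w=(w',w'')\in\C^2\oplus\C^2$. For very general $\alpha_1,\alpha_2,\alpha_3$, set $t_i=\alpha_i^2$ and $Q_i(w)=\alpha_ir_i(w')+r_i(w'')$. Consider the quartic
\begin{equation}\label{eq:kummer}
\sum_{i=1}^3\frac{Q_i(w)^2}{t_i-1}=0.
\end{equation}
Let $\cH_0\subset\mathrm{PGL}_4$ be generated by $(w',w'')\mapsto(w',-w'')$ and by the maps $(a,b)\mapsto(a,-b)$ and $(a,b)\mapsto(b,a)$ applied to both $w'$ and $w''$. Together with the exchange of $w'$ and $w''$, it generates the standard Heisenberg group $\cH\simeq(\Z/2)^4$.

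The quartic is $\cH$-invariant, since $\sum r_i^2=0$. It is singular at the common zeros of the $Q_i$, and a general point of $\PP^3$ is such a zero for a suitable choice of the $\alpha_i$. The $\cH$-invariant quartic singular at a general point is a general Kummer quartic, on which $\cH$ acts as $B[2]$ \cite[\S10.3]{Dol}. So we may take \eqref{eq:kummer} as the equation of $\Km$.

In the plane parametrizing the quadrics $y\cdot Q=\sum y_iQ_i$, consider the pencil of conics
\[
\Omega_t(y)=\sum(t_i-t)y_i^2,\qquad\Omega_\infty(y)=\sum y_i^2,
\]
and put $\delta(t)=\det\Omega_t=\prod(t_i-t)$. The determinant of $y\cdot Q$ is $\Omega_0(y)\Omega_\infty(y)$. Equation \eqref{eq:kummer} says that the line with coefficients $Q_i(w)$ is tangent to $\Omega_1$.

For general $z=(z',z'')$, let $F$ be the section of $\Km$ by the plane $\det(z',w')+\det(z'',w'')=0$. All constructions below are defined over the function field $k$ of the space $\PP^3$ of these planes. Let $\ell(x)$ be the line with coefficients
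\[
\ell_i(x)=\alpha_ir_i(z')+xr_i(z'').
\]
Then $\ell(0)$ and $\ell(\infty)$ are general tangents to $\Omega_0$ and $\Omega_\infty$. They meet at a general point $o$, and rescaling $z''$ rescales the parameter $x$.

Our first curve is
\[
C=\{(t,x)\in\PP^1\times\PP^1\mid\ell(x)\text{ is tangent to }\Omega_t\}.
\]
It has bidegree $(2,2)$ and equation $\delta(t)\sum\ell_i(x)^2/(t_i-t)=0$. It has the following properties.
\begin{enumerate}
\item[(a)] The curve $C$ is smooth of genus $1$. The map $t\colon C\to\PP^1$ is ramified at points $c_1,\dots,c_4$, lying over $t_1,t_2,t_3$ and over the parameter of the conic through $o$.
\item[(b)] The curve $C$ is transverse to the curves $x=0$, $x=\infty$, $x=1$ and $x=t$. It meets the first at $(0,0)$ and at a point $p_0$, and the second at $(\infty,\infty)$ and at a point $p_\infty$. It meets the third at two points, and the fourth at $(0,0)$, $(\infty,\infty)$ and two more points.
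\item[(c)] The six points in (b) other than $(0,0)$ and $(\infty,\infty)$ are distinct. Their $t$-coordinates avoid $0,1,\infty,t_1,t_2,t_3$, and $t(p_0)\ne t(p_\infty)$.
\end{enumerate}
Indeed, (a) describes the tangents from a general point to the conics of a pencil. For $x=0,\infty$, (b) and (c) hold because $\ell(0)$ and $\ell(\infty)$ are general tangents. Rescaling $x$ moves the other two curves in the pencils $x=\kappa$ and $x=\kappa t$, and Bertini's theorem applies.

Let $\pi\colon D\to C$ be the smooth double cover defined by
\begin{equation}\label{eq:legendre}
u^2=\delta(t)\,x(x-1)(x-t),
\end{equation}
and let $\iota$ be its involution. The right hand side is a form of bidegree $(4,4)$. Its divisor on $C$ is the sum of the six points in (c) and of twice $(0,0)+(\infty,\infty)+c_1+c_2+c_3$. Since $\sum c_i$ is equivalent to two fibres of $t$, the ramification divisor of $\pi$ satisfies
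\begin{equation}\label{eq:ram}
\mathrm{Ram}(\pi)\sim\pi^*(p_0+p_\infty+c_4).
\end{equation}
The Prym variety $\Pi=\Prym(D/C)$ has dimension $3$, and the kernel of its polarization $\Theta_\Pi$ is $K=\pi^*\Jac(C)[2]$ \cite{Mum74}. The points of $K$ are $k$-rational, because the $c_i$ are.

Our second curve $A$ is the set of $y$ such that $y\cdot Q$ cuts a singular conic on the plane of $F$. Evaluating the adjugate of $y\cdot Q$ on this plane gives its equation:
\[
\Omega_\infty(y)\sum\alpha_ir_i(z')y_i+\Omega_0(y)\sum r_i(z'')y_i=0.
\]
So $A$ is the union of the sets $\ell(x)\cap\Omega_x$. The function $x=\Omega_0/\Omega_\infty$ has degree $2$ on $A$, with four simple branch points by (b), two of which are $0$ and $\infty$. Hence $A$ is a smooth cubic, and $\sqrt{\Omega_0\Omega_\infty}$ defines a connected \'etale double cover of it. Moreover, $A$ meets $\Omega_1$ in six distinct points: the base points of the pencil and $\ell(1)\cap\Omega_1$.

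\subsection{Comparing the abelian threefolds}

We combine the trigonal construction \cite{Rec,Don} with a degenerate case of the bigonal construction \cite{Pan}. The description of a quartic by a cubic and a conic is classical, see \cite{Ver,Bru,BS}.

\begin{lemma}\label{lem:isogeny}
There is an isogeny $\beta\colon J\to\Pi$ over $k$ with $\beta^*\Theta_\Pi=2\Theta_J$.
\end{lemma}

\begin{proof}
The map $Q$ sends $F$ with degree $4$ onto the dual conic of $\Omega_1$. A tangent line to $\Omega_1$ gives a pencil of conics in the plane of $F$, whose four base points form the corresponding fibre. The three partitions of these points into pairs correspond to the three singular conics of the pencil, and the six pairs correspond to their components. Thus the trigonal construction yields the \'etale double cover
\[
A_2=A\bigl(\sqrt{\Omega_1},\sqrt{\Omega_0\Omega_\infty}\bigr)\longrightarrow A_1=A\bigl(\sqrt{\Omega_1}\bigr).
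\]
Here we use that the two rulings of a quadric surface are defined over the square root of its determinant. Recillas' theorem gives a canonical isomorphism $\Prym(A_2/A_1)\simeq J$, under which $\Theta_{A_2}$ restricts to $2\Theta_J$.

Let $\widetilde A=A(\sqrt{\Omega_0\Omega_1\Omega_\infty})$ be the other ramified intermediate cover. It has equation $v^2=x(x-1)\Omega_\infty(y)$. Put $\Pi'=\Prym(\widetilde A/A)$. Pullback to $A_2$ defines an isogeny $\gamma\colon\Pi'\to J$ with $\gamma^*\Theta_J=\Theta_{\Pi'}$. Its kernel consists of classes pulled back from $A$.

Now let $(t,x,u)$ be a general point of $D$, and let $y,y'$ be the two points of $\ell(x)\cap\Omega_x$. The restriction of a nondegenerate ternary form to a tangent line is minus its determinant times a square. So $\Omega_t|_{\ell(x)}=\delta(t)\lambda^2$ for a linear form $\lambda$ defined over $k(C)$. Since $\Omega_t=\Omega_x+(x-t)\Omega_\infty$, the formulas
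\[
v=\frac{u\lambda(y)}{x-t},\qquad v'=\frac{u\lambda(y')}{x-t}
\]
define lifts of $y$ and $y'$ to $\widetilde A$. In terms of the polar forms, we have
\[
vv'=x(x-1)\Bigl(\Omega_\infty(y,y')+\frac{\Omega_x(y,y')}{x-t}\Bigr),\qquad\Omega_x(y,y')\ne0.
\]
So $vv'$ distinguishes the two values of $t$, and the four points of $D$ over $x$ correspond to the four ways of lifting $\{y,y'\}$.

Let $\Psi\colon\Jac(\widetilde A)\to\Jac(D)$ be induced by the correspondence which sends a lift of $y$ to the two lifted pairs containing it. These two points lie over a full fibre of $x\colon C\to\PP^1$, so $\Psi$ takes values in $\Pi$. A fibre of $\widetilde A\to A$ goes to a full fibre of $x\colon D\to\PP^1$, so $\Psi$ kills the classes pulled back from $A$. Finally, ${}^t\Psi\Psi$ sends a lift $\tilde y$ to $2\tilde y$ plus the fibre over $y'$, so it acts on $\Pi'$ as multiplication by $2$. Therefore $\Psi\colon\Pi'\to\Pi$ is an isogeny with $\Psi^*\Theta_\Pi=2\Theta_{\Pi'}$, and it factors as $\beta\circ\gamma$.
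\end{proof}

\begin{corollary}\label{cor:quotient}
There is a subgroup $\Delta_1\subset B^\vee[2]$ such that $\Pi/K\simeq(J/\langle\eta\rangle)/\Delta_1$ over $k$.
\end{corollary}

\begin{proof}
By Lemma~\ref{lem:isogeny}, the kernel $I$ of $\beta$ is an isotropic subgroup of $J[2]$, and $K=I^\perp/I$. So $\Pi/K=J/I^\perp$. It suffices to prove that $\eta\in I$, for then $\eta\in I^\perp\subset\eta^\perp$.

Let the plane of $F$ tend to a general tangent plane of $\Km$. Then $F$ acquires a node, and $\widetilde F$ becomes the union of two translates of $\theta$. The cover $\widetilde F\to F$ is thus trivial on the complement of the vanishing cycle, so the class of this cycle modulo $2$ is $\eta$. By the Picard--Lefschetz formula, the monodromy group on $J[2]$ contains the map $a\mapsto a+\langle a,\eta\rangle\eta$. If $\eta\notin I$, there is an element $a\in I^\perp$ with $\langle a,\eta\rangle=1$, and this map moves the class of $a$ in $I^\perp/I$. This contradicts the rationality of the points of $K$.
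\end{proof}

\subsection{The K3 surface}

Equation \eqref{eq:legendre} defines an elliptic K3 surface over the $t$-line. It is a quadratic twist of the Legendre family, with fibres of type $I_0^*$ over $t_1,t_2,t_3$ and $I_2$ over $0,1,\infty$. We denote by $e_0$ the zero section $x=\infty$, and by $e_1$ the $2$-torsion section $x=0$.

Let $R\simeq\PP^1$ be the $(\Z/2)^2$-cover of the $t$-line branched over $t_1,t_2,t_3$. The relatively minimal model $Y\to R$ of the pullback is a K3 surface with twelve fibres of type $I_2$. The section $e_1$ meets the identity component over $t=1$, and the other component over $t=0,\infty$.

Let $S\to R$ be the minimal resolution of the quotient of $Y$ by translation by $e_1$. It has eight fibres $I_1$, over $t=0,\infty$, and four fibres $I_4$, over $t=1$. The kernel of the dual isogeny is generated by a section $\varepsilon$, and we use the same letter for translation by it. The fixed points of $\varepsilon$ are the nodes of the fibres $I_1$. The surface $S/\varepsilon$ is obtained from $Y$ by contracting the nonidentity components over $t=0,\infty$.

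The Galois group of $R$ acts on $S$ and commutes with $\varepsilon$. It acts symplectically, since the quotient is birational to a K3 surface. This defines the action of $G$. The lattice $\NS(S)^G$ contains three independent classes: the fibre $\mathfrak f$, the sum of the zero section and $\varepsilon$, and the sum of the fibre components which meet neither of these two sections.

Let $\Dh$ be the normalization of $D\times_{\PP^1}R$. The function $(t_i-t)/(t_j-t)$ has divisor $2c_i-2c_j$ on $C$, and $\pi^*$ is injective on $\Jac(C)$. So $\Dh\to D$ is a connected \'etale $(\Z/2)^2$-cover, and
\begin{equation}\label{eq:kernel}
\ker\bigl(\Pic(D)\to\Pic(\Dh)\bigr)=K.
\end{equation}
The map $\Dh\to R$ has degree $4$ and is \'etale over $t=0,1,\infty$. From (b) and (c), we read off the position of $\Dh$ in $Y$.
\begin{itemize}
\item Over $t=0,\infty$, it meets each component of a fibre in two points. Over $t=1$, it meets only the identity components.
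\item It meets $e_1$ and $e_0$ transversally, in the preimages of the points $\tilde p_0,\tilde p_\infty\in D$ above $p_0,p_\infty$. Thus $\Dh\cdot(e_0+e_1)=8$.
\item It is not invariant under translation by $e_1$, because $t(p_0)\neq t(p_\infty)$. Thus $\Dh\to S$ is birational onto its image.
\end{itemize}

\subsection{Constructing the bundles}

We use the spectral construction of \cite{FMW}. The surface $\mathcal S=\Dh\times_RS$ is smooth, and $G$ acts on it, with $\varepsilon$ acting trivially on $\Dh$. Let $\mathcal D_1\subset\mathcal S$ be the divisor of pairs having the same image in $S/\varepsilon$. Let $\mathcal D_0$ be the preimage of the union of the zero section and $\varepsilon$. Let $\cP$ be the twist of $\cO(\mathcal D_1-\mathcal D_0)$, by a line bundle from $\Dh$, which is trivialized along the zero section.

The line bundle $\cP$ is $G$-linearized and has degree zero on every component of every fibre over $\Dh$. It is the pullback of the normalized Poincar\'e bundle by the map $\Dh\to\Pic^0(S/R)\subset S$. As $\iota$ acts by $-1$ on $\Pic^0(S/R)$, we have a canonical isomorphism $\cP\otimes\iota^*\cP\simeq\cO$. It is $G$-equivariant: for $\varepsilon$, note that on the generic fibre it is pulled back from $S/\varepsilon$.

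For $L\in\Pi$, let $\widehat L$ be the pullback to $\Dh$ of $L(\tilde p_0+\tilde p_\infty)$, tensored with $\omega_R^{-1}$. We set
\[
\mathcal L=\cP\otimes\widehat L,\qquad E_{z,L}=(\mathrm{pr}_S)_*\mathcal L.
\]

\begin{proposition}\label{prop:admissible}
The bundle $E=E_{z,L}$ is admissible, and it is slope stable for some generic polarization.
\end{proposition}

\begin{proof}
The map $\mathcal S\to S$ is finite and flat of degree $4$, so $E$ is a $G$-linearized bundle of rank $4$.

\emph{The symplectic form.} The ramification divisor of $\Dh\to R$ is the pullback of $\mathrm{Ram}(\pi)+\pi^*c_4$. The linearized bundle $\omega_R^{-2}$ is the pullback of $\cO(1)$ from the $t$-line, which gives $\cO(2c_4)$ on $C$. By \eqref{eq:ram}, we obtain an equivariant isomorphism $\widehat L\otimes\iota^*\widehat L\simeq\omega_{\Dh/R}$, and hence
\[
\mathcal L\otimes\iota^*\mathcal L\simeq\omega_{\mathcal S/S}.
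\]
Composing with the trace gives a $G$-invariant perfect pairing on $E$. At a fixed point, $\iota$ acts by $+1$ on the left hand side and by $-1$ on the right hand side. So the isomorphism is anti-invariant, and the pairing is alternating.

\emph{The second Chern class.} The derived direct image of $\cP$ on $\Dh$ is a torsion sheaf in degree $1$. Its length is the intersection number of $\Dh$ with the zero section of $\Pic^0(S/R)$, which is $\Dh\cdot(e_0+e_1)=8$. Thus $8-c_2(E)=\chi(E)=-8$.

\emph{The traces.} An element of $G\smallsetminus\{1,\varepsilon\}$ acts freely on $\Dh$, so its trace on the fibre of $E$ at a fixed point is zero. Let $p$ be a fixed point of $\varepsilon$. It has four preimages in $\mathcal S$. Two of them correspond to points of $\Dh$ on the identity component of the fibre of $Y$. They do not lie on $\mathcal D_0\cup\mathcal D_1$, so $\varepsilon$ acts on $\mathcal L$ by $+1$ there. At each of the other two, $\mathcal D_1$ meets the nodal fibre at its node with multiplicity $2$, so $\mathcal D_1$ is smooth. Its local equation is then anti-invariant, and $\varepsilon$ acts by $-1$. The trace is again zero.

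\emph{Stability.} On the geometric generic fibre of $S\to R$, the bundle $E$ is a sum of four distinct line bundles of degree zero, permuted transitively by the Galois group. So every subsheaf $E_1$ of rank $1$, $2$ or $3$ satisfies $c_1(E_1)\cdot\mathfrak f\le-1$. For an invariant ample class $H_0$, the degrees $c_1(E_1)\cdot H_0$ are bounded above. Hence $E$ is slope stable for $H_0+j\mathfrak f$ when $j\gg0$, and in particular it is simple. Varying $H_0$, we see that the convex cone of invariant polarizations for which $E$ is stable has nonempty interior. It therefore contains a generic one.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:example}]
Let $\boldsymbol\Pi$ be the family of the varieties $\Pi$ over a dense open set of planes. By Proposition~\ref{prop:admissible} and openness of stability, we have a rational map from $\boldsymbol\Pi$ to an admissible component $Z$. We determine its general fibres.

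The curve $C_z$ determines the $\ell_i(x)^2$ up to a common factor. So two general points $z$ give the same curve if and only if they lie in the same $\cH_0$-orbit. Using $\sum r_i^2=0$, we can rewrite the equation of $C_z$ as
\[
\delta(t)\sum_i\frac{r_i(z'')^2x^2+2\alpha_ir_i(z')r_i(z'')x+t\,r_i(z')^2}{t_i-t}=0.
\]
Translation by $e_1$ is given by $x\mapsto t/x$, and we see that it has the effect of exchanging $z'$ and $z''$. Thus each $g\in\cH$ gives an isomorphism $D_z\to D_{gz}$, namely the identity or translation by $e_1$. This isomorphism respects $\iota$, the divisor $\tilde p_0+\tilde p_\infty$ and the map $\Dh\to S$. We get an action of $\cH$ on $\boldsymbol\Pi$ which preserves the zero section and the underlying bundle of $E_{z,L}$. By \eqref{eq:kernel}, translations by $K$ preserve this bundle too.

Conversely, the restriction of $E_{z,L}$ to the generic fibre determines the image of $\Dh$ in $S$, hence the $\cH$-orbit of $z$. An isomorphism $E_{z,L}\simeq E_{z,L'}$ preserves the four summands on the geometric generic fibre, so it is $\cO_{\mathcal S}$-linear. It gives $\widehat L\simeq\widehat L'$, that is, $L-L'\in K$. As $\dim Z=6$, we conclude that $Z$ is birational to $(\boldsymbol\Pi/K)/\cH$.

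By Corollary~\ref{cor:quotient}, $\boldsymbol\Pi/K$ is birational to $X_B/\Delta_1$. It now carries two actions of $\cH\simeq B[2]$: the one above, and the one coming from $X_B$. They agree on the base and preserve the zero section. Both are symplectic, the first because the symplectic form is the pullback of $\sigma_M$. For each $g$, they therefore differ by a symplectic automorphism of the abelian scheme over the base. The symplectic form identifies its Lie algebra with the cotangent bundle of the base, so this automorphism is the identity. Hence $Z$ is birational to $X_B/\Delta$, with $\Delta=B[2]\times\Delta_1$.
\end{proof}

\section{Deformations and change of polarization}\label{sec:def}

\subsection{Deforming an admissible component}

In this subsection, $Z$ is an admissible component for an arbitrary pair $(S,H)$ with $H$ generic.

\begin{lemma}\label{lem:canonical}
The complement of $Z\cap\Mb_{\rm reg}$ in $Z$ has codimension at least $2$. The variety $Z^\nu$ has trivial canonical class and canonical singularities.
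\end{lemma}

\begin{proof}
By \cite{Kal}, $\Mb$ has a canonical finite stratification by smooth Poisson subvarieties, each of them symplectic. Let $p$ be a point of $Z$ in a stratum $O$. The Hamiltonian flows of the $G^+$-invariant functions near $p$ preserve the fixed locus, hence preserve $Z$. Their vector fields span the invariant part of $T_pO$. So $Z\cap O$ is open in the fixed locus of $O$, which is symplectic and thus of even dimension. This proves the first claim.

The form $\sigma_M^3$ trivializes the canonical bundle of the symplectic manifold $Z\cap\Mb_{\rm reg}$. It extends to a resolution of $Z$, because $\sigma_M$ extends to a resolution of $\Mb$. The second claim follows.
\end{proof}

Let $T$ be a small ball in the deformation space of $(S,G,H)$. It has dimension $5$, and it is an open subset of the period domain of $V\cap H^\perp$. We may assume that $H$ stays generic on $T$. We need the following result of Bakker and Lehn.

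\begin{proposition}[{\cite[Prop.~5.22]{BL}}]\label{prop:BL}
Let $M\to\Mb$ be a $\Q$-factorial terminalization of a projective primitive symplectic variety. A small deformation of $M$ along which the orthogonal complement of $H^2(\Mb,\Q)$ in $H^2(M,\Q)$ remains of type $(1,1)$ induces a locally trivial deformation of $\Mb$.
\end{proposition}

\begin{proposition}\label{prop:lt}
The component $Z$ deforms to admissible components $Z_t$ for $(S_t,H)$, $t\in T$, and the varieties $Z_t^\nu$ form a locally trivial family. The map $\mu\colon V\to H^2(Z^\nu,\Q)$ is injective.
\end{proposition}

\begin{proof}
The classes in $V^\perp$ remain algebraic on $T$, so the spaces $M_t$ of \S\ref{sec:moduli} form a flat family. By Kawamata--Viehweg vanishing, the contraction defined by $\mu(H)$ commutes with base change. So the $\Mb_t$ form the induced deformation of $\Mb$, and $G^+$ acts on the total space as in Lemma~\ref{lem:Mbar}. The period $\mu(\sigma_{S_t})$ of $M_t$ stays in $\mu(V_\C)\subset H^2(\Mb,\C)$. By Proposition~\ref{prop:BL}, the family of the $\Mb_t$ is locally trivial.

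Near a fixed point, lift the coordinate vector fields of $T$ and average them over $G^+$. Their flows give an equivariant local trivialization. Hence the fixed loci, and their normalizations, form locally trivial families. Such proper families are topologically trivial over a small ball, compatibly with their smooth loci \cite[Prop.~5.1]{AV}. The connected component containing $Z^\nu$ gives the $Z_t^\nu$. Each $Z_t$ is admissible, since admissibility is a locally constant condition on fixed stable bundles.

It suffices to prove injectivity for very general $t$. Then $V\cap H^\perp$ is an irreducible Hodge structure, and $\mu$ is nonzero on its $(2,0)$-part. So $\mu$ embeds it, and the image contains no nonzero Hodge class. In particular, the image does not contain the ample class $\mu(H)$.
\end{proof}

\begin{corollary}\label{cor:deform}
Let $X$ be of OG6 type, and let $f\colon X\to Z$ be a finite surjective morphism. Then $f$ deforms to finite surjective morphisms $X_t\to Z_t$ for $t\in T$. The map
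\[
\varphi=f^*\circ\mu\colon V\to H^2(X,\Q)
\]
is an isomorphism of Hodge structures for all $t$, and the pairs $(X_t,\varphi(H))$ form a locally complete family of polarized manifolds. If $\rho(X)\ge2$, then $\varphi$ multiplies the quadratic forms by a positive constant.
\end{corollary}

\begin{proof}
The form $f^*\sigma_M$ is a nonzero multiple of $\sigma_X$, so $f$ is \'etale over $Z\cap\Mb_{\rm reg}$. By Lemma~\ref{lem:canonical} and purity, $X\to Z^\nu$ is \'etale over the smooth locus. By topological triviality, this \'etale cover extends to the family of smooth loci. Normalize the family of the $Z_t^\nu$ in the extended cover. The result is locally the product of $T$ with an open subset of $X$, so it is a smooth proper family $X_t$.

The map $\varphi$ is injective by Proposition~\ref{prop:lt}, and $b_2(X)=8$, so it is bijective. The period of $X_t$ is $\varphi(\sigma_{S_t})$, and it depends on $5$ parameters. This is the dimension of the deformation space of $(X,\varphi(H))$, so the family is locally complete.

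Since $q(\varphi(\sigma_{S_t}))=0$ for all $t$, we have $q(\varphi(\alpha))=c\,\alpha^2$ on $V\cap H^\perp$. The constant $c$ can be computed on $\sigma_S+\overline\sigma_S$, so it is positive and does not depend on $H$. If $\rho(X)\ge2$, then $\NS(S)^G$ has rank at least $2$, and we can move $H$ in its chamber without changing $\varphi$. The union of the resulting hyperplanes is Zariski dense in $V$, so the identity holds on $V$.
\end{proof}

\subsection{A finite model}

\begin{proposition}\label{prop:finite}
There is a projective hyperk\"ahler manifold $X_0$, birational to $X_B$, with a finite surjective morphism to an admissible component.
\end{proposition}

\begin{proof}
Take $Z$ and $\Delta$ as in Theorem~\ref{thm:example}. The group $\Delta$ acts trivially on $H^2(X_B,\Z)$, and its nontrivial elements have fixed loci of codimension at least $4$. So $X_B/\Delta$ is $\Q$-factorial and terminal, with trivial canonical class and Picard number $3$.

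Let $Z'\to Z^\nu$ be a $\Q$-factorial terminalization \cite{BCHM}. By Lemma~\ref{lem:canonical}, $Z'$ and $X_B/\Delta$ are birational minimal models. They are therefore isomorphic in codimension $1$, and $\rho(Z')=3$. On the other hand, Proposition~\ref{prop:lt} embeds $\NS(S)^G$ in $\NS(Z^\nu)_\Q$, so $\rho(Z^\nu)\ge3$. Hence $Z'\to Z^\nu$ contracts no curve, and $Z'=Z^\nu$.

Let $X_0$ be the normalization of $Z^\nu$ in the function field of $X_B$. It is isomorphic to $X_B$ in codimension $1$. The cover $X_0\to Z^\nu$ is \'etale in codimension $1$, so $X_0$ is terminal with trivial canonical class. Every Weil divisor class on $X_0$ is $\Delta$-invariant, so it has a multiple pulled back from $Z^\nu$, and $X_0$ is $\Q$-factorial. A $\Q$-factorial terminal minimal model of a projective hyperk\"ahler manifold is smooth \cite{Nam}, \cite[\S6]{GLR}. So $X_0$ is a hyperk\"ahler manifold.
\end{proof}

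The manifold $X_0$ is of OG6 type \cite{Huy99}. It has Picard number $3$, and it has a nonzero isotropic divisor class, coming from the fibration of $X_B$.

\subsection{Reaching every polarization}

Corollary~\ref{cor:deform} applies only to polarizations in one chamber. To reach the other types, we first move to a point of Picard number $2$ at which this chamber is large.

\begin{proposition}\label{prop:all}
Every deformation class of polarized manifolds of OG6 type contains a locally complete family whose members have property $(*)$.
\end{proposition}

\begin{proof}
Apply Corollary~\ref{cor:deform} to $X_0$. Put $\Lambda=H^2(X_0,\Z)$, and scale $H$ so that $h=\varphi(H)$ lies in $\Lambda$. Let $e\in\NS(X_0)$ be isotropic, with $q(e,h)>0$. Let $l_0\in\Lambda$ be a parallel transport of a polarization in the given deformation class.

We use two facts. Two polarized hyperk\"ahler manifolds are deformation equivalent if a parallel transport operator matches their polarizations \cite[\S7]{Mar}. The monodromy group of $X_0$ is $O^+(\Lambda)$ \cite{MR}. The orbit of $l_0$ is Zariski dense in an affine quadric, so we may assume that $q(l_0,e)\ne0$ and that $l_0\notin\langle h,e\rangle_\Q$. The vector
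\[
n=q(h,e)\,l_0-q(l_0,e)\,h
\]
is then not proportional to $e$. Since $e^\perp$ is indefinite, we can choose $a\in\Lambda\cap e^\perp$ with $q(a)q(l_0,e)<0$ and $n\notin\langle e,a\rangle_\Q$. For $j\in\Z$, consider the image of $l_0$ under an Eichler transvection:
\[
l_j=l_0+j\bigl(q(l_0,e)a-q(l_0,a)e\bigr)-\tfrac{j^2}{2}\,q(a)q(l_0,e)\,e.
\]
It lies in the monodromy orbit of $l_0$, and $l_j/j^2$ tends to a positive multiple of $e$. In particular, $b_j=q(h,l_j)$ tends to $+\infty$.

The function $t\mapsto q(\sigma_{X_t},e)$ on $T$ vanishes at $0$, but not identically. For $j\gg0$, the function $t\mapsto q(\sigma_{X_t},l_j)$ therefore vanishes along a nonempty hypersurface of $T$. Let $t$ be a very general point of it. Then $\NS(X_t)_\Q=\langle h,l_j\rangle_\Q$.

We claim that, for $j\gg0$, the classes $H$ and $\varphi^{-1}(l_j)$ lie in the same chamber for $S_t$. Otherwise, there is a short class whose image $\xi=xh-yl_j$ under $\varphi$ is orthogonal to a point of the segment $[h,l_j]$. Then $xy>0$ and $q(\xi,h)q(\xi,l_j)\le0$. Writing $c=q(h)q(l_0)$, the last inequality reads
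\[
q(h)x^2+q(l_0)y^2\le\Bigl(b_j+\frac{c}{b_j}\Bigr)xy.
\]
It follows that
\begin{equation}\label{eq:negative}
q(\xi)\le-\Bigl(b_j-\frac{c}{b_j}\Bigr)xy.
\end{equation}
Choose $w\in\Lambda$ orthogonal to $e$ and $a$, with $q(n,w)\ne0$. We have
\[
q(\xi,e)=xq(h,e)-yq(l_0,e),\qquad q(\xi,w)=xq(h,w)-yq(l_0,w).
\]
This linear system does not depend on $j$, and its determinant is $-q(n,w)\neq0$. As $\xi$ lies in the fixed lattice $\varphi(H^2(S,\Z)^G)$, the denominators of $x$ and $y$ are bounded. So $xy$ is bounded below by a positive constant, and the right hand side of \eqref{eq:negative} tends to $-\infty$. But $q(\xi)$ is bounded, because $\varphi$ is a similitude. This proves the claim.

By Lemma~\ref{lem:Mbar}, $Z_t$ is also an admissible component for $(S_t,\varphi^{-1}(l_j))$, and $l_j$ is ample on $X_t$. The pair $(X_t,l_j)$ belongs to the given deformation class. Applying Corollary~\ref{cor:deform} to it, we obtain a locally complete family whose members dominate admissible components. They have property $(*)$ by Theorem~\ref{thm:criterion}.
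\end{proof}

\section{Surface decompositions and Lagrangian coverings}

We can now prove the results stated in the introduction.

\begin{theorem}\label{thm:main}
Every projective hyperk\"ahler manifold $X$ of OG6 type has property $(*)$, with a K3 surface $S$ of Picard number $14+\rho(X)$. In particular, $X$ is surface decomposable.
\end{theorem}

\begin{proof}
Choose a polarization on $X$. Polarized deformations are unobstructed, so $X$ and a member of the family of Proposition~\ref{prop:all} are fibres of one smooth projective family over a smooth variety, which is versal at each point. Lemma~\ref{lem:special} gives $(*)$ for $X$. By \eqref{eq:corr}, we have $22-\rho(S)=8-\rho(X)$. A resolution of $\Gamma$ is a surface decomposition.
\end{proof}

Following \cite{VoiCo}, a subvariety of codimension $c$ in $X$ is \emph{algebraically coisotropic} if the restriction of $\sigma_X$ to it is pulled back, by a rational map, from a variety of dimension $6-2c$. The next two deductions follow \cite{VoiTri}.

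\begin{corollary}\label{cor:covering}
For $c=1,2,3$, every projective manifold of OG6 type is swept out by algebraically coisotropic subvarieties of codimension $c$. In particular, it has a Lagrangian covering.
\end{corollary}

\begin{proof}
Let $\Gamma^\circ\subset\Gamma$ be a dense open set which is \'etale over $X$ and $S^3$. Let $C_1,\dots,C_c$ vary in a pencil of curves on $S$. Consider the components of the preimage in $\Gamma^\circ$ of $C_1\times\dots\times C_c\times S^{3-c}$, and the closures of their images in $X$. They have codimension $c$ and sweep out $X$. On each component, $\sigma_X$ is pulled back from $S^{3-c}$. So the images are coisotropic with algebraic leaves, and $\sigma_X$ descends to the space of leaves. For $c=3$, they are Lagrangian.
\end{proof}

A \emph{triangle variety} for $X$ is a subvariety of $X^3$ which is Lagrangian for $\sum\mathrm{pr}_i^*\sigma_X$, dominates each factor, and is generically finite onto its image under each projection to $X^2$.

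\begin{corollary}\label{cor:triangle}
Every projective manifold $X$ of OG6 type has a triangle variety. For each integer $m\ne0$, there is a $6$-dimensional subvariety of $X\times X$, dominating both factors, on which $\mathrm{pr}_2^*\sigma_X=m\,\mathrm{pr}_1^*\sigma_X$.
\end{corollary}

\begin{proof}
As $\rho(S)\ge15$, the surface $S$ has an elliptic fibration with a section \cite[Ch.~14]{HuyK3}. So $S^3\to(\PP^1)^3$ is a Lagrangian fibration with a section. The triples of points in a smooth fibre with sum zero define a triangle variety for $S^3$. Fibrewise multiplication by $m$ multiplies the symplectic form by $m$, and we consider its graph.

In both cases, we have a subvariety $\Xi\subset(S^3)^r$ which dominates each factor $S^3$. Each coordinate of its general point therefore lies in the image of $\Gamma^\circ$. Take a component of the preimage of $\Xi$ in $(\Gamma^\circ)^r$, and the closure of its image in $X^r$. The maps involved are \'etale and match the symplectic forms, so this subvariety has the required properties.
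\end{proof}

\begin{thebibliography}{99}

\bibitem{AV} E.~Amerik and M.~Verbitsky. Contraction centers in families of hyperk\"ahler manifolds. \emph{Selecta Math.} 27, 2021.

\bibitem{ASF} E.~Arbarello, G.~Sacc\`a, and A.~Ferretti. Relative Prym varieties associated to the double cover of an Enriques surface. \emph{J. Differential Geom.} 100, 2015.

\bibitem{BL} B.~Bakker and C.~Lehn. The global moduli theory of symplectic varieties. \emph{J. Reine Angew. Math.} 790, 2022.

\bibitem{BCHM} C.~Birkar, P.~Cascini, C.~Hacon, and J.~McKernan. Existence of minimal models for varieties of log general type. \emph{J. Amer. Math. Soc.} 23, 2010.

\bibitem{Bru} N.~Bruin. The arithmetic of Prym varieties in genus 3. \emph{Compos. Math.} 144, 2008.

\bibitem{BS} N.~Bruin and E.~C. Sert\"oz. Prym varieties of genus four curves. \emph{Trans. Amer. Math. Soc.} 373, 2020.

\bibitem{Dol} I.~Dolgachev. \emph{Classical algebraic geometry: a modern view}. Cambridge University Press, 2012.

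\bibitem{Don} R.~Donagi. The fibers of the Prym map. In \emph{Curves, Jacobians, and abelian varieties}, Contemp. Math. 136, 1992.

\bibitem{FGLZ} S.~Feyzbakhsh, H.~Guo, Z.~Liu, and S.~Zhang. Lagrangian families of Bridgeland moduli spaces from Gushel--Mukai fourfolds. arXiv:2404.11598.

\bibitem{FF} S.~Floccari and L.~Fu. The Hodge conjecture for Weil fourfolds with discriminant 1 via singular OG6-varieties. Preprint, 2025.

\bibitem{FMW} R.~Friedman, J.~Morgan, and E.~Witten. Vector bundles over elliptic fibrations. \emph{J. Algebraic Geom.} 8, 1999.

\bibitem{GLR} D.~Greb, C.~Lehn, and S.~Rollenske. Lagrangian fibrations on hyperk\"ahler manifolds: on a question of Beauville. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 46, 2013.

\bibitem{Huy99} D.~Huybrechts. Compact hyperk\"ahler manifolds: basic results. \emph{Invent. Math.} 135, 1999.

\bibitem{HuyK3} D.~Huybrechts. \emph{Lectures on K3 surfaces}. Cambridge University Press, 2016.

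\bibitem{HL} D.~Huybrechts and M.~Lehn. \emph{The geometry of moduli spaces of sheaves}. Cambridge University Press, second edition, 2010.

\bibitem{Kal} D.~Kaledin. Symplectic singularities from the Poisson point of view. \emph{J. Reine Angew. Math.} 600, 2006.

\bibitem{KLS} D.~Kaledin, M.~Lehn, and C.~Sorger. Singular symplectic moduli spaces. \emph{Invent. Math.} 164, 2006.

\bibitem{Kul} V.~Kulikov. Degenerations of K3 surfaces and Enriques surfaces. \emph{Math. USSR Izv.} 11, 1977.

\bibitem{Li} J.~Li. Algebraic geometric interpretation of Donaldson's polynomial invariants. \emph{J. Differential Geom.} 37, 1993.

\bibitem{Mar} E.~Markman. A survey of Torelli and monodromy results for holomorphic-symplectic varieties. In \emph{Complex and differential geometry}, Springer, 2011.

\bibitem{MT} D.~Markushevich and A.~Tikhomirov. New symplectic $V$-manifolds of dimension four via the relative compactified Prymian. \emph{Internat. J. Math.} 18, 2007.

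\bibitem{MR} G.~Mongardi and A.~Rapagnetta. Monodromy and birational geometry of O'Grady's sixfolds. \emph{J. Math. Pures Appl.} 146, 2021.

\bibitem{MRS} G.~Mongardi, A.~Rapagnetta, and G.~Sacc\`a. The Hodge diamond of O'Grady's six-dimensional example. \emph{Compos. Math.} 154, 2018.

\bibitem{MW} G.~Mongardi and M.~Wandel. Automorphisms of O'Grady's manifolds acting trivially on cohomology. \emph{Algebr. Geom.} 4, 2017.

\bibitem{Mum68} D.~Mumford. Rational equivalence of 0-cycles on surfaces. \emph{J. Math. Kyoto Univ.} 9, 1969.

\bibitem{Mum74} D.~Mumford. Prym varieties I. In \emph{Contributions to analysis}, Academic Press, 1974.

\bibitem{Nam} Y.~Namikawa. On deformations of $\Q$-factorial symplectic varieties. \emph{J. Reine Angew. Math.} 599, 2006.

\bibitem{Nik} V.~Nikulin. Finite groups of automorphisms of K\"ahlerian K3 surfaces. \emph{Trudy Moskov. Mat. Obshch.} 38, 1979.

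\bibitem{OG03} K.~O'Grady. A new six-dimensional irreducible symplectic variety. \emph{J. Algebraic Geom.} 12, 2003.

\bibitem{OG13} K.~O'Grady. Moduli of sheaves and the Chow group of K3 surfaces. \emph{J. Math. Pures Appl.} 100, 2013.

\bibitem{Pan} S.~Pantazis. Prym varieties and the geodesic flow on $\mathrm{SO}(n)$. \emph{Math. Ann.} 273, 1986.

\bibitem{PR13} A.~Perego and A.~Rapagnetta. Deformation of the O'Grady moduli spaces. \emph{J. Reine Angew. Math.} 678, 2013.

\bibitem{PR23} A.~Perego and A.~Rapagnetta. Irreducible symplectic varieties from moduli spaces of sheaves on K3 and Abelian surfaces. \emph{Algebr. Geom.} 10, 2023.

\bibitem{PR24} A.~Perego and A.~Rapagnetta. The second integral cohomology of moduli spaces of sheaves on K3 and Abelian surfaces. \emph{Adv. Math.} 440, 2024.

\bibitem{PP} U.~Persson and H.~Pinkham. Degeneration of surfaces with trivial canonical bundle. \emph{Ann. of Math.} 113, 1981.

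\bibitem{Rec} S.~Recillas. Jacobians of curves with $g^1_4$'s are the Prym's of trigonal curves. \emph{Bol. Soc. Mat. Mexicana} 19, 1974.

\bibitem{Saf} P.~Safronov. Symplectic implosion and the Grothendieck--Springer resolution. \emph{Transform. Groups} 22, 2017.

\bibitem{Ver} A.~Verra. The fibre of the Prym map in genus three. \emph{Math. Ann.} 276, 1987.

\bibitem{VoiK} C.~Voisin. Intrinsic pseudo-volume forms and $K$-correspondences. In \emph{The Fano Conference}, Univ. Torino, 2004.

\bibitem{VoiRat} C.~Voisin. Rational equivalence of 0-cycles on K3 surfaces and conjectures of Huybrechts and O'Grady. In \emph{Recent advances in algebraic geometry}, Cambridge University Press, 2015.

\bibitem{VoiCo} C.~Voisin. Remarks and questions on coisotropic subvarieties and 0-cycles of hyper-K\"ahler varieties. In \emph{K3 surfaces and their moduli}, Birkh\"auser, 2016.

\bibitem{VoiTri} C.~Voisin. Triangle varieties and surface decomposition of hyper-K\"ahler manifolds. arXiv:1810.11848.

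\bibitem{VoiLef} C.~Voisin. On the Lefschetz standard conjecture for Lagrangian covered hyper-K\"ahler varieties. \emph{Adv. Math.} 396, 2022.

\end{thebibliography}
\end{document}
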